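\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{discussion}[theorem]{Discussion}

\newcommand{\then}{\underline{then}}
\newcommand{\Then}{\underline{Then}}
\newcommand{\when}{\underline{when}}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newenvironment{PROOF}[1]
 {\begin{proof}\renewcommand{\qedsymbol}{$\square_{\text{#1}}$}}
 {\end{proof}}

\begin{document}

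\title[Reflexive groups and double limits]{Reflexive abelian groups and the double limit condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine in ZFC which integer matrices, of any size, occur as tables of values $h_j(g_i)$ with $g_i$ in a reflexive abelian group and $h_j$ in its dual. They are exactly the matrices containing no ladder whose length is the first measurable cardinal. Equivalently, a homomorphism from a free group to a power of $\bbZ$ factors through a reflexive group if and only if its double dual takes values in that power.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Contents}
\bigskip

\noindent \S0 Introduction
\medskip

\noindent \S1 Reflexive groups from thin families
\begin{enumerate}
\item[] [Any function of the intersection of two sets from a thin family is realized in a reflexive group.]
\end{enumerate}

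\noindent \S2 Thin families from double limits
\begin{enumerate}
\item[] [By the revised GCH theorem, any matrix whose iterated limits commute is such a function.]
\end{enumerate}

\noindent \S3 Factoring through reflexive groups
\begin{enumerate}
\item[] [We deduce the main theorem, a dichotomy for homomorphisms, and some other consequences.]
\end{enumerate}

\section{Introduction}

All groups are abelian. We write $G^*=\mathrm{Hom}(G,\bbZ)$, and call $G$ reflexive if the evaluation map $G\to G^{**}$ is an isomorphism.

By a theorem of {\L}o\'s, the free group $\bbZ^{(I)}$ and the product $\bbZ^I$ are reflexive precisely when $|I|$ is below the first measurable cardinal $\mu$. Eklof and Mekler \cite[Problem (DG)]{EM} asked whether any reflexive group reaches this cardinal. Shelah \cite{Sh904} found one of cardinality $\mu$. He conjectured that there are arbitrarily large ones, and proved this under several additional hypotheses, among them $\mathbf V=\mathbf L$.

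So a measurable cardinal restricts reflexive groups, but not simply by bounding their size. Our aim is to say exactly what it forbids about the way such a group is paired with its dual.

\begin{definition}\label{d:real}
A \emph{matrix} is a function $M:I\times J\to\bbZ$, where $I,J$ are non-empty sets.
\begin{enumerate}
\item[(a)] $M$ is \emph{realized} in a reflexive group $G$ \when\ there are $g_i\in G$ and $h_j\in G^*$ with $M(i,j)=h_j(g_i)$ for all $i,j$. It is \emph{realizable} if there is such a $G$.
\item[(b)] A \emph{$\mu$-ladder} in $M$ is a sequence $\langle(i_\alpha,j_\alpha):\alpha<\mu\rangle$ such that, for some integers $m\ne n$,
\[
M(i_\alpha,j_\beta)=m\ \text{ if }\alpha<\beta,\qquad
M(i_\alpha,j_\beta)=n\ \text{ if }\alpha>\beta .
\]
\end{enumerate}
\end{definition}

If there is no measurable cardinal, every matrix is realized in $\bbZ^{(I)}$. So we assume from now on that $\mu$ exists. A set is \emph{small} if its cardinality is $<\mu$.

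\begin{definition}\label{d:thin}
A non-empty family $\cS\subseteq\cP(T)$ is \emph{thin} \when\ it is closed under subsets, and no set of cardinality $\mu$ has all its small subsets in $\cS$. In particular, the members of a thin family are small.
\end{definition}

If $p$ is an $\aleph_1$-complete ultrafilter on $I$, each $a\in\bbZ^I$ is constant on a member of $p$. We denote this constant by $\lim_{i\to p}a(i)$.

\begin{theorem}\label{main}
For a matrix $M:I\times J\to\bbZ$ the following are equivalent.
\begin{enumerate}
\item[(a)] $M$ is realizable.
\item[(b)] For all $\aleph_1$-complete ultrafilters $p$ on $I$ and $q$ on $J$,
\[
\lim_{i\to p}\lim_{j\to q}M(i,j)=\lim_{j\to q}\lim_{i\to p}M(i,j).
\]
\item[(c)] $M$ has no $\mu$-ladder.
\item[(d)] There are a thin family $\cS$, sets $u_i,v_j\in\cS$ and a function $f:\cS\to\bbZ$ such that $M(i,j)=f(u_i\cap v_j)$ for all $i,j$.
\end{enumerate}
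The group in \textup{(a)} can be taken of cardinality at most $(|I|+|J|)^{<\mu}$.
\end{theorem}

Thus the ultrafilter limits which make $\bbZ^{(\mu)}$ non-reflexive are the only obstruction, and larger measurable cardinals add nothing. Shelah's conjecture follows from the case of an identity matrix. The theorem applies equally to the incidence matrix of any projective plane, to the order of any tree with no chain of cardinality $\mu$, and to the relation ``$u\cap v$ is infinite'' on $[\lambda]^{\aleph_0}$.

The statement is modelled on Banach space theory. Clause (b) corresponds to the double limit criterion of Grothendieck \cite{Gr}, and (c) to the order property of model theory. The implication (b)$\Rightarrow$(a) corresponds to the factorization theorem of Davis, Figiel, Johnson and Pe{\l}czy\'nski \cite{DFJP}, and (b)$\Rightarrow$(d) to the theorem of Amir and Lindenstrauss \cite{AL}. The proof in \cite{DFJP} interpolates between norms, which we do not have. We start instead from the duality between orthogonal families used in \cite[\S1]{Sh904}, with reflexive groups in place of the copies of $\bbZ$.

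We quote two theorems. The first is due to Specker and {\L}o\'s, see \cite[Chapter III]{EM}. The second is Shelah's revised GCH theorem \cite{Sh460}, in the covering form which is also used in \cite[\S2]{Sh904}.

\begin{fact}\label{los}
If $T$ is small, \then\ every homomorphism $\bbZ^T\to\bbZ$ is a finite integer combination of coordinate projections.
\end{fact}

\begin{fact}\label{rgch}
If $\kappa$ is an uncountable strong limit cardinal and $\lambda\ge\kappa$, \then\ there are $\theta<\kappa$ and a family of at most $\lambda$ members of $[\lambda]^{<\kappa}$ such that every set in $[\lambda]^{<\kappa}$ is covered by at most $\theta$ members of the family.
\end{fact}

\begin{convention}\label{conv}
Fix a normal ultrafilter $D$ on $\mu$. ``For most $\alpha$'' means on a set in $D$, and $\lim_\alpha$ is the limit along $D$. The following standard facts are used freely:
\begin{enumerate}
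\item[(a)] $\mu$ is strongly inaccessible and $\mu\to(\mu)^2_2$;
\item[(b)] every $\aleph_1$-complete ultrafilter is $\mu$-complete;
\item[(c)] if $e_\kappa\subseteq\mu$ for $\kappa<\mu$ and $e=\{\alpha:\alpha\in e_\kappa$ for most $\kappa\}$, then $e\cap\kappa=e_\kappa\cap\kappa$ for most $\kappa$.
\end{enumerate}
For a statement $\varphi$, we let $[\varphi]$ be $1$ if $\varphi$ holds and $0$ otherwise.
\end{convention}

\begin{observation}\label{colour}
\textup{1)} Let $\theta<\mu$ and let $\cF\subseteq\cP(\mu)$ be closed under subsets. If every $\beta<\mu$ is a union of at most $\theta$ members of $\cF$, \then\ some unbounded $E\subseteq\mu$ has all its small subsets in $\cF$.

\noindent\textup{2)} If $\cS$ is thin, \then\ so is the family $\cS^\sigma$ of countable unions of members of $\cS$.
\end{observation}

\begin{PROOF}{\ref{colour}}
1) Choose $c_\beta:\beta\to\theta$ with all fibres in $\cF$, and put $c(\alpha)=\lim_\beta c_\beta(\alpha)$. On any small set, $c$ agrees with $c_\beta$ for most $\beta$. So an unbounded fibre of $c$ will serve as $E$.

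\noindent 2) Suppose that a set of cardinality $\mu$ has all its small subsets in $\cS^\sigma$. Identify it with $\mu$ and apply (1) with $\theta=\aleph_0$. The resulting $E$ contradicts the thinness of $\cS$.
\end{PROOF}

\section{Reflexive groups from thin families}

Here we prove (d)$\Rightarrow$(a) of \ref{main}, in a stronger form suited to induction.

\begin{theorem}\label{realize}
Assume that $\cS\subseteq\cP(T)$ is thin, that $u_i,v_j\in\cS$ and $f_i:\cP(u_i)\to\bbZ$ for $i\in I$, $j\in J$, and that $L:I\times J\to\bbZ$ is realizable. \Then\ the matrix $L(i,j)\,f_i(u_i\cap v_j)$ is realizable.
\end{theorem}

\begin{PROOF}{\ref{realize}}
Clearly the realizable matrices are closed under finite sums, and under multiplying the rows or the columns by integers. We use induction on $|T|$, for all choices of the other data.
\medskip

\noindent\underline{Case 1}: $T$ is small.

Let $A,g_i,h_j$ realize $L$. The product $A^{\cP(T)}$ is reflexive by \ref{duality}(2) below. Use its elements $\langle f_i(u_i\cap F)g_i:F\subseteq T\rangle$ and the functionals $a\mapsto h_j(a(v_j))$.
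\medskip

\noindent\underline{Case 2}: $|T|=\lambda\ge\mu$.

Without loss of generality $T=\lambda$. By the induction hypothesis we may use Claim \ref{sum} below. First, for any sets $u'_i\in\cS$ and any $\zeta\le\lambda$, the matrix
\[
L_\zeta(i,j)=L(i,j)\,[u'_i\cap v_j\cap\zeta=\emptyset]
\]
is realizable. This follows by induction on $\zeta$ from \ref{sum}, used with non-zero terms only at singletons, because
\[
L_\zeta(i,j)=L(i,j)-\sum_{t<\zeta}[t\in u'_i]\,[t\in v_j]\,L_t(i,j),
\]
where only the term with $t=\min(u'_i\cap v_j)$ can be non-zero.

Now take $\zeta=\lambda$ and $u'_i=u_i\setminus F$. We see that for each $F\in\cS$ the matrix
\[
M_F(i,j)=L(i,j)\,f_i(u_i\cap F)\,[F\subseteq u_i]\,[F\subseteq v_j]\,[(u_i\setminus F)\cap v_j=\emptyset]
\]
is realizable. Its entry at $(i,j)$ vanishes unless $F=u_i\cap v_j$. By \ref{sum} the matrix $\sum_FM_F$ is realizable, and it is the required one.
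\end{PROOF}

\begin{definition}\label{d:perp}
Let $\langle A_t:t\in T\rangle$ be reflexive groups. For $g\in\prod_tA_t$ and $h\in\prod_tA_t^*$ we write $g\perp h$ \when\ $h(t)(g(t))=0$ for all but finitely many $t$. In this case $\langle g,h\rangle=\sum_th(t)(g(t))$. For a subset $K$ of one of the products, $K^\perp$ consists of the members of the other product orthogonal to all of $K$.
\end{definition}

The next claim extends \cite[1.6]{Sh904}, where all the $A_t$ are $\bbZ$.

\begin{claim}\label{duality}
\textup{1)} Assume that $G\subseteq\prod_tA_t$, $H=G^\perp$ and $G=H^\perp$, and that all members of $G$ and of $H$ have small support. \Then\ $\langle\ ,\ \rangle$ identifies $H$ with $G^*$ and $G$ with $H^*$. In particular $G$ is reflexive.

\noindent\textup{2)} Direct sums and products of small families of reflexive groups are reflexive.
\end{claim}

\begin{PROOF}{\ref{duality}}
1) The set $G=H^\perp$ is a group, contains $\bigoplus_tA_t$, and is closed under coordinatewise multiplication by members of $\bbZ^T$. So the map $H\to G^*$ is injective.

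Given $\phi\in G^*$, put $h(t)=\phi{\restriction}A_t$. Let $g\in G$ have support $S$, and apply \ref{los} to the homomorphism $c\mapsto\phi(cg)$ on $\bbZ^S$. We get $g\perp h$ and $\phi(g)=\langle g,h\rangle$. Thus $h\in G^\perp=H$ represents $\phi$. As $A_t^{**}=A_t$, the same argument gives $H^*=G$.

\noindent 2) Apply (1) to $\bigoplus_tA_t$ and $\prod_tA_t^*$, and to $\prod_tA_t$ and $\bigoplus_tA_t^*$.
\end{PROOF}

To use \ref{duality} we must keep the supports small after passing to a double orthogonal. For this we prepare the groups $A_t$ in advance.

\begin{convention}\label{ind}
For the rest of this section $\lambda\ge\mu$ is a cardinal, the statement of \ref{realize} holds whenever $|T|<\lambda$, the family $\cS\subseteq\cP(\lambda)$ is thin, and $u_i,v_j\in\cS$ for $i\in I$, $j\in J$.
\end{convention}

\begin{definition}\label{d:loc}
Let $F\subseteq\lambda$ be small, $A$ reflexive and $h_j\in A^*$ for $j\in J$. We say that $(A,\bar h)$ is \emph{$F$-localized for $\bar v$} \when\ for every non-zero $\phi\in A^*$ and every ordinal $t\in F$ there is $w\in\cS$ such that:
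\begin{enumerate}
\item[$\odot$] for every finite $e\subseteq t\setminus w$ there is $a\in A$ with $\phi(a)\neq0$ and with $h_j(a)=0$ whenever $v_j\cap e\neq\emptyset$.
\end{enumerate}
\end{definition}

\begin{claim}\label{loc}
Let $F,A,\bar h$ be as in \ref{d:loc}. There are a reflexive group $C$ and extensions $h'_j\in(A\oplus C)^*$ of the $h_j$ such that $(A\oplus C,\bar h')$ is $F$-localized for $\bar v$, and $h'_j=0$ whenever $h_j=0$.
\end{claim}

\begin{PROOF}{\ref{loc}}
\underline{Stage A}: The construction.

For $t\in F$ let
\[
\cN^0_t=\{N\subseteq t:N\cap s\in\cS\text{ for every }s\in N\},\qquad \cN_t=(\cN^0_t)^\sigma .
\]
The family $\cN^0_t$ is closed under subsets. It contains all singletons from $t$ and all subsets of $t$ which belong to $\cS$. If $E\subseteq t$ has order type $\mu$ and all its small subsets are in $\cN^0_t$, then $E\cap s\in\cS$ for all $s\in E$, which is impossible. So $\cN^0_t$ is thin, and by \ref{colour}(2) so is $\cN_t$.

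For each finite sequence $\eta$ of members of $F$ we choose a reflexive group $B_\eta$ and functionals $h_j^\eta\in B_\eta^*$. For the empty sequence take $A$ and the $h_j$. Given $\eta$ and $t\in F$, consider the matrix
\[
\big((b,N,f),j\big)\longmapsto h^\eta_j(b)\,f(N\cap v_j),
\]
whose rows are indexed by all $b\in B_\eta$, $N\in\cN_t$ and $f:\cP(N)\to\bbZ$. As $|t|<\lambda$ and $v_j\cap t\in\cN_t$, it is realizable by \ref{ind}. Let $B_{\eta^\frown t}$ and the $h_j^{\eta^\frown t}$ come from a realization. We may take $h_j^{\eta^\frown t}=0$ whenever $h_j^\eta=0$.

Let $A\oplus C=\bigoplus_\eta B_\eta$, which is reflexive by \ref{duality}(2), and let $h'_j$ agree with $h^\eta_j$ on $B_\eta$.
\medskip

\noindent\underline{Stage B}: Finding $w$.

Let $\phi\ne0$ and $t\in F$ be given. If $\phi$ does not vanish on $\bigcap_j\ker h'_j$, then $\odot$ holds with $w=\emptyset$. So assume that it does vanish there. Then
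\begin{enumerate}
\item[$(*)$] $\phi(a)$ depends only on the function $j\mapsto h'_j(a)$.
\end{enumerate}
Choose $\eta$ and $b\in B_\eta$ with $\phi(b)\neq0$. For $N\in\cN_t$ and $f:\cP(N)\to\bbZ$ we have an element $a_{N,f}\in B_{\eta^\frown t}$ with
\[
h'_j(a_{N,f})=h'_j(b)\,f(N\cap v_j)\quad\text{for all }j.
\]
By $(*)$, the map $\phi_N(f)=\phi(a_{N,f})$ is a homomorphism on $\bbZ^{\cP(N)}$. By \ref{los},
\[
\phi_N(f)=\sum_{z\in Z_N}c_N(z)f(z)
\]
for a finite set $Z_N\subseteq\cP(N)$ and non-zero integers $c_N(z)$. Using $(*)$ again, we get:
\begin{enumerate}
\item[(i)] $\phi_N(1)=\phi(b)$, so $Z_N\neq\emptyset$;
\item[(ii)] $\phi_N(f)=0$ if $f$ vanishes on $\cS\cap\cP(N)$, so $Z_N\subseteq\cS$;
\item[(iii)] if $N\subseteq N'$ then $\phi_N(f)=\phi_{N'}(z\mapsto f(z\cap N))$, so $Z_N\subseteq\{z\cap N:z\in Z_{N'}\}$.
\end{enumerate}
Thus $|Z_N|$ is monotone in $N$. As $\cN_t$ is closed under countable unions, $|Z_N|$ attains a maximum, say at $N_0$. For $N_0\subseteq N\subseteq N'$, intersection with $N$ is then a bijection from $Z_{N'}$ onto $Z_N$.

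Fix $z\in Z_{N_0}$. For $N\supseteq N_0$ in $\cN_t$, let $z_N$ be the member of $Z_N$ with $z_N\cap N_0=z$. Put $w=\bigcup_Nz_N$. As $\cN_t$ is directed, $w\cap N=z_N$ for all such $N$. By (ii), $w\cap N\in\cS$ for every $N\in\cN_t$.

It follows that $w\in\cS$. Otherwise let $\zeta\le t$ be least with $w\cap\zeta\notin\cS$. Then $N=w\cap\zeta$ belongs to $\cN^0_t$, while $w\cap N=N\notin\cS$, a contradiction.
\medskip

\noindent\underline{Stage C}: Checking $\odot$.

Let $e\subseteq t\setminus w$ be finite, let $N=N_0\cup e$, and let $f$ be the characteristic function of $\{z_N\}$. Then $\phi(a_{N,f})=c_N(z_N)\neq0$. If $v_j$ meets $e$, then $N\cap v_j\ne w\cap N=z_N$, so $h'_j(a_{N,f})=0$.
\end{PROOF}

\begin{claim}\label{sum}
The matrix $\sum_{F\in\cS}M_F$ is realizable \when:
\begin{enumerate}
\item[(a)] each $M_F:I\times J\to\bbZ$ is realizable;
\item[(b)] $M_F(i,j)=0$ unless $F\subseteq u_i\cap v_j$;
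\item[(c)] for each $(i,j)$, only finitely many $M_F(i,j)$ are non-zero.
\end{enumerate}
\end{claim}

\begin{PROOF}{\ref{sum}}
\underline{Stage A}: For each $F$ there is a realization $A_F,g_i^F,h_j^F$ of $M_F$ such that:
\begin{enumerate}
\item[$\circledast_1$] $g_i^F=0$ unless $F\subseteq u_i$, and $h_j^F=0$ unless $F\subseteq v_j$;
\item[$\circledast_2$] $(A_F,\bar h^F)$ is $F$-localized for $\bar v$, and $(A_F^*,\bar g^F)$ is $F$-localized for $\bar u$.
\end{enumerate}
Indeed, by (a) and (b) there is a realization $A,g_i,h_j$ satisfying $\circledast_1$. Apply \ref{loc} to $(A,\bar h)$ and $\bar v$, getting $C$ and functionals $(h_j,d_j)\in A^*\oplus C^*$. Apply it also to $(A^*,\bar g)$ and $\bar u$, getting $C'$ and functionals $(g_i,d'_i)\in A\oplus C'^*$. Put
\[
A_F=A\oplus C\oplus C'^*,\qquad g_i^F=(g_i,0,d'_i),\qquad h_j^F=(h_j,d_j,0).
\]
This still realizes $M_F$ and satisfies $\circledast_1$. Being localized is preserved by adding a reflexive summand on which all the given functionals vanish. Hence $\circledast_2$ holds.
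\medskip

\noindent\underline{Stage B}: The group.

We use \ref{d:perp} for the groups $A_F\oplus A_F$, $F\in\cS$. Define $\mathbf g_i(F)=(g_i^F,0)$ and $\mathbf h_j(F)=(h_j^F,0)$. By (c) we have $\mathbf g_i\perp\mathbf h_j$, and $\langle\mathbf g_i,\mathbf h_j\rangle=\sum_FM_F(i,j)$.

Let $\cM$ be a maximal family of countably infinite subsets of the index set $\cS$ with pairwise finite intersections. For $m\in\cM$ fix a bijection $k_m:m\to\omega$.

Let $G_0$ consist of the $\mathbf g_i$ and of all $g$ which are orthogonal to every $\mathbf h_j$ and which, for some $m\in\cM$, vanish outside $m$ and have the form
\[
g(F)=(a_F,\;k_m(F)\,a_F)\qquad(F\in m).
\]
Let $H_0$ consist of the $\mathbf h_j$ and of all $h$ which are orthogonal to every $\mathbf g_i$ and which, for some $m\in\cM$, vanish outside $m$ and have the form
\[
h(F)=(k_m(F)\,b_F,\;-b_F)\qquad(F\in m).
\]
Any $g,h$ of these two forms are orthogonal. If they have the same $m$, then $h(F)(g(F))=0$ for all $F$; otherwise their supports have finite intersection. Hence $H_0\subseteq G_0^\perp$.

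Put $H=G_0^\perp$ and $G=H^\perp$. Then $G^\perp=H$, $H_0\subseteq H$ and $G_0\subseteq G\subseteq H_0^\perp$. By \ref{duality}(1), it remains to show that the members of $G_0^\perp$ and of $H_0^\perp$ have small support.
\medskip

\noindent\underline{Stage C}: The supports are small.

Suppose that the support of $h\in G_0^\perp$ is not small. A small set has a small power set. So we can choose, by induction on $\alpha<\mu$, a set $F_\alpha$ in the support of $h$ and an ordinal $t_\alpha\in F_\alpha\setminus\bigcup_{\beta<\alpha}F_\beta$. Passing to a subsequence, we may assume that the $t_\alpha$ increase.

Write $h(F_\alpha)=(\phi_\alpha,\psi_\alpha)\ne0$. As $A_{F_\alpha}^*$ is torsion-free, $\phi_\alpha+k\psi_\alpha=0$ for at most one $k<\omega$. After thinning again, there is $k_*$ such that $\phi_\alpha+k\psi_\alpha\neq0$ for all $\alpha$ and all $k\geq k_*$. For such $k$, let $w_{\alpha,k}\in\cS$ be given by $\circledast_2$ for this functional and for $t_\alpha\in F_\alpha$. Put $w_\alpha=\bigcup_kw_{\alpha,k}\in\cS^\sigma$.

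Colour each pair $\alpha<\beta$ according to whether $t_\alpha\in w_\beta$, and take a homogeneous set $E$ of cardinality $\mu$. If the answer on $E$ were positive, all small subsets of $\{t_\alpha:\alpha\in E\}$ would be in $\cS^\sigma$, contrary to \ref{colour}(2). So it is negative.

By the maximality of $\cM$, there are $m\in\cM$ and $\alpha(0)<\alpha(1)<\dots$ in $E$ such that $F_{\alpha(n)}\in m$ and $k(n):=k_m(F_{\alpha(n)})\geq k_*$ for all $n$. The finite set $e_n=\{t_{\alpha(l)}:l<n\}$ is contained in $t_{\alpha(n)}\setminus w_{\alpha(n)}$. By $\odot$ there is $a_n\in A_{F_{\alpha(n)}}$ such that
\[
(\phi_{\alpha(n)}+k(n)\psi_{\alpha(n)})(a_n)\neq0,\qquad
h_j^{F_{\alpha(n)}}(a_n)=0\ \text{ if }v_j\cap e_n\neq\emptyset.
\]
Let $g(F_{\alpha(n)})=(a_n,k(n)a_n)$, and let $g$ vanish elsewhere.

If $h_j^{F_{\alpha(n)}}(a_n)\neq0$, then $t_{\alpha(n)}\in v_j$ by $\circledast_1$, whereas $t_{\alpha(l)}\notin v_j$ for $l<n$. For a given $j$ this happens for at most one $n$. So $g\perp\mathbf h_j$ for every $j$, and hence $g\in G_0$. But $g$ is not orthogonal to $h$, a contradiction.

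For $g\in H_0^\perp$ the argument is symmetric. If $g(F_\alpha)=(a,a')\neq0$, use the functionals $ka-a'$ on $A_{F_\alpha}^*$ in place of $\phi_\alpha+k\psi_\alpha$, the sets $u_i$ in place of the $v_j$, and the second half of $\circledast_2$.
\end{PROOF}

\section{Thin families from double limits}

We now prove (b)$\Rightarrow$(d) of \ref{main}. No groups appear in this section.

\begin{theorem}\label{structure}
If a matrix satisfies clause \textup{(b)} of \ref{main}, \then\ it satisfies clause \textup{(d)}.
\end{theorem}

\begin{PROOF}{\ref{structure}}
By \ref{completion}(2) below it is enough to deal with complete matrices, in the sense of \ref{d:complete}. For these the statement is Claim \ref{local}.
\end{PROOF}

\begin{definition}\label{d:complete}
A matrix $M:X\times Y\to\bbZ$ is \emph{complete} \when:
\begin{enumerate}
\item[(a)] its rows $M(x,\cdot)$ are pairwise distinct, and so are its columns;
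\item[(b)] for every sequence $\langle y_\alpha:\alpha<\mu\rangle$ in $Y$ there is $y\in Y$, denoted $\lim_\alpha y_\alpha$, such that $M(x,y)=\lim_\alpha M(x,y_\alpha)$ for all $x$;
\item[(c)] the same holds for sequences in $X$.
\end{enumerate}
\end{definition}

\begin{claim}\label{completion}
\textup{1)} A complete matrix has no $\mu$-ladder.

\noindent\textup{2)} If $M_0:I\times J\to\bbZ$ satisfies \ref{main}\textup{(b)}, \then\ there are a complete $M:X\times Y\to\bbZ$ and $x_i\in X$, $y_j\in Y$ with $M_0(i,j)=M(x_i,y_j)$.
\end{claim}

\begin{PROOF}{\ref{completion}}
1) Given a ladder $\langle(x_\alpha,y_\alpha):\alpha<\mu\rangle$ with values $m,n$, let $x=\lim_\alpha x_\alpha$ and $y=\lim_\alpha y_\alpha$. Then $m=\lim_\alpha M(x_\alpha,y)=M(x,y)=\lim_\beta M(x,y_\beta)=n$, a contradiction.

\noindent 2) Let $X$ and $Y$ be the sets of $\aleph_1$-complete ultrafilters on $I$ and on $J$, and let $M(p,q)$ be the common value of the two iterated limits. On principal ultrafilters this gives $M_0$.

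Given $p_\alpha\in X$ for $\alpha<\mu$, let $p=\{A\subseteq I:A\in p_\alpha$ for most $\alpha\}\in X$. Computing with the limit over $I$ outermost, we get $M(p,q)=\lim_\alpha M(p_\alpha,q)$. The other order of limits gives the same for $Y$. Finally, identify equal rows and equal columns.
\end{PROOF}

\begin{convention}\label{top}
For the rest of this section $M:X\times Y\to\bbZ$ is complete, and $X\cap Y=\emptyset$. Statements about $Y$ apply to $X$ as well.

We say that $y,z\in Y$ \emph{agree on} a set $R$ if $M(x,y)=M(x,z)$ for all $x\in R\cap X$. Give $Y$ the topology in which the basic neighbourhoods of $y$ are
\[
V(y,R)=\{z\in Y:z\text{ agrees with }y\text{ on }R\},\qquad R\subseteq X\text{ small}.
\]
These sets are clopen, and small subsets of $Y$ are closed. If $y=\lim_\alpha y_\alpha$, then each neighbourhood of $y$ contains $y_\alpha$ for most $\alpha$. Hence a closed set which contains most $y_\alpha$ contains $y$.
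\end{convention}

The main step is Claim \ref{point}. Its induction resembles the one used by Gruenhage \cite{Gru} for Corson compacta. A set of cardinality $\lambda$ may have more than $\lambda$ small subsets, so we cannot close under operations on all of them. We use only the subsets supplied by \ref{rgch}, as Kojman \cite{Ko} and Soukup \cite{So} did for almost disjoint families.

\begin{definition}\label{d:centre}
1) For each set $B$ fix a family $\cQ(B)$ of small subsets of $B$, closed under subsets, as follows. If $B$ is small, $\cQ(B)=\cP(B)$. Otherwise $|\cQ(B)|\le|B|$, and for every uncountable strong limit $\kappa<\mu$ there is $\theta<\kappa$ such that every set in $[B]^{<\kappa}$ is a union of at most $\theta$ members of $\cQ(B)$. To obtain it, take all subsets of members of the $\mu$ families given by \ref{rgch}.

\noindent 2) A point $y\in Y$ is the \emph{centre} of an infinite set $s\subseteq Y$ \when\ for each $x\in X$, fewer than $|s|$ members $z$ of $s$ have $M(x,z)\neq M(x,y)$. As the columns are distinct, a set has at most one centre.
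\end{definition}

\begin{claim}\label{cover}
If $\{y_\alpha:\alpha<\kappa\}\subseteq B_\kappa$ for all $\kappa<\mu$, \then\ there is an unbounded $E\subseteq\mu$ such that for every $\beta<\mu$,
\[
\{y_\alpha:\alpha\in E\cap\beta\}\in\bigcup_{\kappa<\mu}\cQ(B_\kappa).
\]
\end{claim}

\begin{PROOF}{\ref{cover}}
For each uncountable strong limit $\kappa<\mu$, take $\theta_\kappa<\kappa$ as in \ref{d:centre}(1) for $B_\kappa$, with $\theta_\kappa=1$ if $B_\kappa$ is small. By normality there is $\theta$ such that $\theta_\kappa=\theta$ for most $\kappa$. Apply \ref{colour}(1) to the family of all $e\subseteq\mu$ with $\{y_\alpha:\alpha\in e\}\in\bigcup_\kappa\cQ(B_\kappa)$.
\end{PROOF}

\begin{claim}\label{frechet}
Let $B\subseteq Y$ and $y\in\overline B\setminus B$. There are distinct $y_\alpha\in B$, for $\alpha<\mu$, such that:
\begin{enumerate}
\item[(a)] for each $x\in X$, the set $e(x)=\{\alpha:M(x,y_\alpha)\neq M(x,y)\}$ is small;
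\item[(b)] for each unbounded $E\subseteq\mu$ there is $\beta<\mu$ such that $y$ is the centre of $\{y_\alpha:\alpha\in E\cap\beta\}$.
\end{enumerate}
\end{claim}

\begin{PROOF}{\ref{frechet}}
By induction choose increasing small sets $R_\alpha\subseteq X$ and points $y_\alpha\in B\cap V(y,R_\alpha)$, so that every $x\in X$ agrees with some member of $R_\alpha$ on $\{y\}\cup\{y_\beta:\beta<\alpha\}$. This is possible because $\mu$ is inaccessible. For $\beta<\alpha$, some member of $R_\alpha$ distinguishes $y_\beta$ from $y$, so $y_\beta\neq y_\alpha$.
\medskip

\noindent{\bf Clause (a)}: Otherwise there are $x$ and an unbounded $e\subseteq\mu$ on which $M(x,y_\beta)$ has a constant value $n\neq m:=M(x,y)$. Let $x_\alpha\in R_\alpha$ agree with $x$ on $\{y\}\cup\{y_\beta:\beta<\alpha\}$. For $\alpha,\beta\in e$ we have $M(x_\alpha,y_\beta)=n$ if $\beta<\alpha$, and $M(x_\alpha,y_\beta)=M(x_\alpha,y)=m$ if $\alpha<\beta$. This contradicts \ref{completion}(1).
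\medskip

\noindent{\bf Clause (b)}: As (a) passes to subsequences, we may assume $E=\mu$. If (b) fails, then for each infinite cardinal $\kappa<\mu$ there is $x_\kappa$ with $|e(x_\kappa)\cap\kappa|=\kappa$. Let $x=\lim_\kappa x_\kappa$. Then $\alpha\in e(x)$ if and only if $\alpha\in e(x_\kappa)$ for most $\kappa$. By \ref{conv}(c), $|e(x)\cap\kappa|=\kappa$ for most $\kappa$, contrary to (a).
\end{PROOF}

\begin{claim}\label{closure}
\textup{1)} $|\overline B|=|B|$ for every $B\subseteq Y$.

\noindent\textup{2)} Let $\langle N_\xi:\xi<\delta\rangle$ be an increasing sequence of closed subsets of $Y$, with $\delta$ a limit ordinal. If each $N_{\xi+1}$ contains all centres of members of $\cQ(N_\xi)$, \then\ $N=\bigcup_{\xi<\delta}N_\xi$ is closed.
\end{claim}

\begin{PROOF}{\ref{closure}}
1) Small sets are closed. For other $B$, by \ref{frechet} and by \ref{cover} with $B_\kappa=B$, every point of $\overline B\setminus B$ is the centre of a member of $\cQ(B)$.

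\noindent 2) Suppose $y\in\overline N\setminus N$, and take $y_\alpha\in N$ as in \ref{frechet}. By \ref{frechet}(a), each neighbourhood of $y$ contains $y_\alpha$ for all large $\alpha$. Hence each of the closed sets $N_\xi$ contains fewer than $\mu$ of these points. This forces $\mathrm{cf}(\delta)=\mu$, so every set $\{y_\alpha:\alpha<\kappa\}$ with $\kappa<\mu$ lies in some $N_\xi$. By \ref{cover} and \ref{frechet}(b), $y$ is the centre of a member of some $\cQ(N_\xi)$. So $y\in N$, a contradiction.
\end{PROOF}

\begin{claim}\label{point}
For every $A\subseteq Y$ there are basic neighbourhoods $V_y$ of the points $y\in A$ such that $\{y\in A:z\in V_y\}$ is small for every $z\in Y$.
\end{claim}

\begin{PROOF}{\ref{point}}
We use induction on $\lambda=|A|$, the case $\lambda<\mu$ being trivial. Let $A=\{a_\xi:\xi<\lambda\}$. We construct an increasing continuous sequence $\langle N_\xi:\xi\le\lambda\rangle$ of closed sets with $N_0=\emptyset$, and define $V_y$ as soon as $y$ enters.

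Let $N_{\xi+1}$ be the closure of the set obtained by adding to $N_\xi$:
\begin{enumerate}
\item[(i)] the point $a_\xi$;
\item[(ii)] all centres of members of $\cQ(N_\xi)$;
\item[(iii)] one point of $\bigcap_{y\in s}V_y$, for each $s\in\cQ(N_\xi)$ for which this intersection is not empty.
\end{enumerate}
By \ref{closure}(2), the unions at limit stages are closed. By \ref{closure}(1), for $\xi<\lambda$ the set $N_\xi$ is small if $\lambda=\mu$, and has cardinality at most $|\xi|+\mu$ if $\lambda>\mu$. So the induction hypothesis gives neighbourhoods $V_y$ for $y\in N_{\xi+1}\setminus N_\xi$. We shrink them so that they miss the closed set $N_\xi$.

Suppose that some $z$ belongs to $V_y$ for at least $\mu$ points $y$. Each layer $N_{\xi+1}\setminus N_\xi$ contains fewer than $\mu$ of these points. So there are strictly increasing $\xi_\alpha$, for $\alpha<\mu$, and $y_\alpha\in N_{\xi_\alpha+1}\setminus N_{\xi_\alpha}$ with $z\in V_{y_\alpha}$. Let $\delta=\sup_\alpha\xi_\alpha$, and let $E$ be given by \ref{cover} for $B_\kappa=N_{\xi_\kappa}$.

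By (iii), for each $\beta<\mu$ there is $z_\beta\in N_\delta$ which lies in $V_{y_\alpha}$ for all $\alpha\in E\cap\beta$. Then $z^*=\lim_\beta z_\beta$ belongs to $N_\delta$ and to $V_{y_\alpha}$ for every $\alpha\in E$, since these sets are closed. For large $\alpha\in E$ we get $z^*\in N_{\xi_\alpha}\cap V_{y_\alpha}=\emptyset$, a contradiction.
\end{PROOF}

\begin{definition}\label{d:block}
Fix neighbourhoods $V_z=V(z,R_z)$ for $z\in X\cup Y$, by applying \ref{point} to all of $Y$ and to all of $X$.

\noindent 1) Let $c(z)=R_z\cup\{w:z\in V_w\}$. This is a small set.

\noindent 2) A small set $P\subseteq X\cup Y$ is a \emph{block} \when:
\begin{enumerate}
\item[(a)] $c(z)\subseteq P$ for all $z\in P$;
\item[(b)] each $y\in Y$ agrees on $P$ with exactly one $r_P(y)\in P\cap Y$;
\item[(c)] each $x\in X$ agrees on $P$ with exactly one $r_P(x)\in P\cap X$.
\end{enumerate}
\end{definition}

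\begin{claim}\label{block}
\textup{1)} If $P$ is a block, \then\ $r_P(z)\in c(z)$ for all $z\in X\cup Y$.

\noindent\textup{2)} Let $d$ assign a small subset of $X\cup Y$ to each finite subset of $X\cup Y$. \Then\ every small subset of $X\cup Y$ is contained in a block closed under $d$.
\end{claim}

\begin{PROOF}{\ref{block}}
1) Let $w=r_P(z)$. Then $R_w\subseteq P$, so $z\in V_w$.

\noindent 2) Starting with the given set, choose an increasing continuous sequence $\langle Q_\alpha:\alpha<\mu\rangle$ of small sets. We demand that $Q_{\alpha+1}$ includes the values of $c$ and $d$ on $Q_\alpha$, and that every member of $X$ or $Y$ agrees on $Q_\alpha$ with a member of $Q_{\alpha+1}$ on the same side. For limit $\kappa$, the set $Q_\kappa$ is then closed under $c$ and $d$, and distinct points of $Q_\kappa$ on the same side do not agree on $Q_\kappa$.

Suppose that no such $Q_\kappa$ is a block. By symmetry we may assume that for most $\kappa$ there is $y_\kappa\in Y$ which agrees on $Q_\kappa$ with no member of $Q_\kappa\cap Y$. We can take $y_\kappa\in Q_{\kappa+1}$.

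Let $y=\lim_\kappa y_\kappa$. For some $\kappa$ we have $y_\kappa\in V_y$, so $y\in c(y_\kappa)\subseteq Q_{\kappa+2}$. Hence $y\in Q_\kappa$ for all large $\kappa$, and for most $\kappa$ there is $x_\kappa\in Q_\kappa$ with $M(x_\kappa,y_\kappa)\neq M(x_\kappa,y)$. By normality and $\mu$-completeness, $x_\kappa$ is constant on a set in $D$. This contradicts $y=\lim_\kappa y_\kappa$.
\end{PROOF}

\begin{claim}\label{local}
The complete matrix $M$ satisfies clause \textup{(d)} of \ref{main}.
\end{claim}

\begin{PROOF}{\ref{local}}
\underline{Stage A}: A sequence of blocks.

List $X\cup Y$ as $\langle z_\alpha:\alpha<\gamma\rangle$. By induction on $\alpha$ we choose blocks $P_\alpha\ni z_\alpha$. We write $r_\alpha=r_{P_\alpha}$ and
\[
S_\alpha(z)=\Big\{\beta<\alpha:r_\beta(z)\notin\bigcup_{\varepsilon<\beta}P_\varepsilon\Big\}.
\]
The map $\beta\mapsto r_\beta(z)$ sends $S_\alpha(z)$ injectively into $c(z)$, so $S_\alpha(z)$ is small. Hence by \ref{block}(2) we can choose $P_\alpha$ so that
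\begin{enumerate}
\item[$(*)_1$] if $z\in P_\alpha$ and $\beta\in S_\alpha(z)$, then $P_\beta\subseteq P_\alpha$.
\end{enumerate}
Let the \emph{level} $\ell(z)$ be the least $\alpha$ with $z\in P_\alpha$. Then
\begin{enumerate}
\item[$(*)_2$] if $r_{\ell(w)}(z)=w$, then $w\in c(z)$, $\ell(w)\le\ell(z)$ and $P_{\ell(w)}\subseteq P_{\ell(z)}$.
\end{enumerate}
Indeed, $w\in c(z)\subseteq P_{\ell(z)}$ by \ref{block}(1), so $\ell(w)\le\ell(z)$. If the inequality is strict, then $\ell(w)\in S_{\ell(z)}(z)$, and $(*)_1$ applies.
\medskip

\noindent\underline{Stage B}: The thin family.

Let $T=\{(x',y')\in X\times Y:\ell(x')=\ell(y')\}$, and put
\[
u_x=\{(x',y')\in T:r_{\ell(x')}(x)=x'\},\qquad
v_y=\{(x',y')\in T:r_{\ell(y')}(y)=y'\}.
\]
These sets are small, by $(*)_2$ and since the blocks are small. Let $\cS$ consist of all their subsets.

Suppose that $t_\alpha\in T$, for $\alpha<\mu$, are distinct and that $\{t_\alpha:\alpha<\beta\}\in\cS$ for every $\beta<\mu$. By symmetry we may assume that there are $x_\beta$ with $\{t_\alpha:\alpha<\beta\}\subseteq u_{x_\beta}$ for all $\beta$. For $t=(x',y')\in T$, the set $\{x:t\in u_x\}=V(x',P_{\ell(x')}\cap Y)$ is closed. So for $x=\lim_\beta x_\beta$, the small set $u_x$ contains every $t_\alpha$. This contradiction shows that $\cS$ is thin.
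\medskip

\noindent\underline{Stage C}: The set $u_x\cap v_y$ determines $M(x,y)$.

We show, by induction on $\max(\ell(x),\ell(y))$, that $u_x\cap v_y$ has a unique member $(x',y')$ of highest level, and that $M(x,y)=M(x',y')$.

If $\ell(x)=\ell(y)$, then by $(*)_2$ this member is $(x,y)$ itself. Otherwise we may assume $\ell(x)<\ell(y)$. Let $y^*=r_{\ell(x)}(y)$. Then $\ell(y^*)\le\ell(x)$ and $M(x,y^*)=M(x,y)$. If $(x',y')\in u_x$, then $P_{\ell(y')}\subseteq P_{\ell(x)}$ by $(*)_2$, and so $r_{\ell(y')}(y^*)=r_{\ell(y')}(y)$. Thus $u_x\cap v_{y^*}=u_x\cap v_y$, and we apply the induction hypothesis to $(x,y^*)$.
\end{PROOF}

\section{Factoring through reflexive groups}

\begin{observation}\label{summand}
Let $G$ be reflexive.

\noindent\textup{1)} The evaluation matrix on $G\times G^*$ is complete and satisfies \ref{main}\textup{(b)}.

\noindent\textup{2)} For $\lambda\geq2$, every subset of $G$ of cardinality at most $\lambda$ lies in a direct summand of cardinality at most $\lambda^{<\mu}$.
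\end{observation}

\begin{PROOF}{\ref{summand}}
1) The pointwise limit of a family in $G^*$ along an $\aleph_1$-complete ultrafilter is additive, so it is in $G^*$. The same holds for $G=G^{**}$. If $g$ is the limit of the $g_i$ along $p$ and $h$ is the limit of the $h_j$ along $q$, both iterated limits of $h_j(g_i)$ equal $h(g)$.

\noindent 2) Apply \S2 to the evaluation matrix. By \ref{block}(2) and a closure argument, the given set lies in some $N\subseteq G\cup G^*$ of cardinality at most $\lambda^{<\mu}$ with the following property: each small subset of $N$ is contained in a block $P\subseteq N$ for which $P\cap G$ is a subgroup. These blocks form a $\mu$-directed family, and $N\cap G$ is a subgroup.

For $g\in G$ the elements $r_P(g)$ lie in the small set $c(g)$. So one value $r(g)$ is taken for cofinally many $P$. It agrees with $g$ on $N\cap G^*$. It is the only member of $N\cap G$ which does so, by the uniqueness in \ref{d:block}(2). Hence $r$ is additive, and is a retraction onto $N\cap G$.
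\end{PROOF}

Direct summands of smaller cardinality were obtained by G\"obel and Shelah \cite[\S3]{GS} for dual groups above a supercompact cardinal.

\begin{proof}[Proof of Theorem \ref{main}]
The implication (a)$\Rightarrow$(b) holds by \ref{summand}(1), (b)$\Rightarrow$(d) is \ref{structure}, and (d)$\Rightarrow$(a) is \ref{realize} with $L$ constantly $1$. Also (b)$\Rightarrow$(c) holds by \ref{completion}.

For (c)$\Rightarrow$(b), suppose that
\[
m=\lim_{i\to p}\lim_{j\to q}M(i,j)\ \neq\ \lim_{j\to q}\lim_{i\to p}M(i,j)=n .
\]
As $p$ and $q$ are $\mu$-complete, we can choose $i_\alpha,j_\alpha$ by induction on $\alpha<\mu$ so that
\begin{align*}
\lim_{j\to q}M(i_\alpha,j)&=m,& M(i_\alpha,j_\beta)&=n\quad(\beta<\alpha),\\
\lim_{i\to p}M(i,j_\alpha)&=n,& M(i_\beta,j_\alpha)&=m\quad(\beta<\alpha).
\end{align*}
This is a $\mu$-ladder.

Finally, a direct summand of a reflexive group is reflexive, so the bound on the cardinality follows from \ref{summand}(2).
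\end{proof}

Let $\sigma:\bbZ^{(\mu)}\to\bbZ^\mu$ be the summation map, $\sigma(a)(\beta)=\sum_{\alpha\le\beta}a(\alpha)$. It plays the role of the universal non-weakly compact operator of Lindenstrauss and Pe{\l}czy\'nski \cite{LP}.

\begin{conclusion}\label{factor}
For a homomorphism $\pi:\bbZ^{(I)}\to\bbZ^J$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\pi$ factors through a reflexive group.
\item[(b)] The range of $\pi^{**}$ is contained in the canonical image of $\bbZ^J$.
\item[(c)] No non-zero multiple of $\sigma$ factors through $\pi$.
\end{enumerate}
\end{conclusion}

\begin{PROOF}{\ref{factor}}
Let $M(i,j)$ be the $j$-th coordinate of the image of the $i$-th generator. Clause (a) says exactly that $M$ is realizable, and it implies (b) by the naturality of evaluation.

Assume (b), and let $p,q$ be $\aleph_1$-complete ultrafilters on $I,J$. The limit along $p$ is a member of $(\bbZ^I)^*=(\bbZ^{(I)})^{**}$, so $\pi^{**}$ sends it to some $a\in\bbZ^J$. Evaluating at the coordinate projections gives $a(j)=\lim_{i\to p}M(i,j)$. Evaluating at the limit along $q$ gives
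\[
\lim_{j\to q}a(j)=\lim_{i\to p}\lim_{j\to q}M(i,j).
\]
So (a) holds by \ref{main}.

The matrix of a non-zero multiple of $\sigma$ has a $\mu$-ladder, so (a) implies (c). If (a) fails, $M$ has a $\mu$-ladder, with values $m\ne n$. Then
\[
M(i_{2\alpha+1},j_{2\beta+2})-M(i_{2\alpha+1},j_0)=(m-n)\,[\alpha\le\beta],
\]
so $(m-n)\sigma$ factors through $\pi$.
\end{PROOF}

For $\cA\subseteq\cP(\lambda)$, let $\mathrm{id}(\cA)$ be the ideal generated by $\cA$ and the finite sets. As in \cite{Sh904}, let $G_\cA$ be the group of all members of $\bbZ^\lambda$ with support in $\mathrm{id}(\cA)$.

\begin{conclusion}\label{more}
\textup{1)} A matrix is realizable if and only if all its submatrices with at most $\mu$ rows and at most $\mu$ columns are realizable.

\noindent\textup{2)} If $\theta<\mu$, the matrices $M_\zeta:I\times J\to\bbZ$ for $\zeta<\theta$ are realizable, and $\Phi:\bbZ^\theta\to\bbZ$ is any function, \then\ $\Phi(\langle M_\zeta(i,j):\zeta<\theta\rangle)$ is realizable.

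\noindent\textup{3)} There is a homomorphism from a reflexive group to $\bbZ^\lambda$ whose range includes $G_\cA$ if and only if $\mathrm{id}(\cA)$ is thin.

\noindent\textup{4)} For every infinite $\lambda$ there is a reflexive group $G$ with $\lambda\le|G|\le\lambda^{<\mu}$. So Conjecture 0.6 of \cite{Sh904} holds.
\end{conclusion}

\begin{PROOF}{\ref{more}}
1) Use \ref{main}(c).

\noindent 2) As $|\bbZ^\theta|<\mu$, the function $\Phi$ commutes with limits along $\aleph_1$-complete ultrafilters. Use \ref{main}(b).

\noindent 3) Such a homomorphism exists exactly when the matrix $M(a,\xi)=a(\xi)$ on $G_\cA\times\lambda$ is realizable. If $\mathrm{id}(\cA)$ is thin, apply \ref{realize} with $u_a$ the support of $a$ and $v_\xi=\{\xi\}$. Otherwise there are distinct $\xi_\beta$, for $\beta<\mu$, such that each set $\{\xi_\beta:\beta<\alpha\}$ is in $\mathrm{id}(\cA)$. The characteristic functions of these sets, together with the $\xi_\alpha$, form a $\mu$-ladder.

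\noindent 4) Apply \ref{main} to the $\lambda\times\lambda$ identity matrix, which satisfies (d) with $u_i=\{i\}$ and $v_j=\{j\}$.
\end{PROOF}

\begin{discussion}
The realizations we construct need not respect linear relations among the rows, and in general they cannot. Let $\Sigma$ be the group of members of $\bbZ^\mu$ with countable support. The matrix $a(\xi)$ on $\Sigma\times\mu$ is realizable by \ref{more}(3). However, \ref{los} gives $\Sigma^*=\bbZ^{(\mu)}$ and $\Sigma^{**}=\bbZ^\mu$. If the inclusion $\Sigma\to\bbZ^\mu$ factored through a reflexive group, then on taking double duals so would the identity of $\bbZ^\mu$, and hence so would $\sigma$. This is impossible by \ref{factor}.

For a homomorphism $\pi:A\to B$ between arbitrary subgroups of powers of $\bbZ$, the condition $\pi^{**}(A^{**})\subseteq B$ is still necessary for factoring through a reflexive group. We do not know whether it is sufficient.
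\end{discussion}

\end{document}
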